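\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\mbA}{\mathbb{A}}
\newcommand{\mbC}{\mathbb{C}}
\newcommand{\mbF}{\mathbb{F}}
\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\mcZ}{\mathcal{Z}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\ur}{\operatorname{ur}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\dra}{\dashrightarrow}
\newcommand{\ep}{\varepsilon}

\title[Domination by products]{Domination of cyclic covers and hypersurfaces \\ by product varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

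\begin{document}

\begin{abstract}
We show that every generically finite dominant rational map from a product of two positive-dimensional varieties to a very general hypersurface of degree $d\ge 9$ has degree divisible by all primes $p<d$. For very general cyclic covers of $\mbP^n$ branched in degree $d$, we prove this for odd $p<d/4$, and for all $p<d$ when one factor is $\mbP^1$. No upper bound on the dimension is needed. It follows that these varieties are not retract rational, and are not stably birational to a conic bundle of the same dimension or to any variety of smaller dimension.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the degrees of dominant maps to cyclic covers and hypersurfaces over $\mbC$. Let us begin with earlier results.

Koll\'ar \cite{Kol1}, \cite[V.5]{Kol2} used reduction modulo $p$ to show that, for many such varieties, $p$ divides the degree of every uniruling. The specialization method of Voisin \cite{Voi} later gave stable irrationality, for hypersurfaces in \cite{Tot} and for cyclic covers of prime degree in \cite{CTP}. Okada \cite{Oka} treated all covering degrees. He proved that a very general cyclic cover of $\mbP^n$, $n\ge3$, with branch degree $d\ge n+1$ is not stably rational. He also proved that it is not birational to a conic bundle if $d\ge n+2$ and the covering degree has an odd prime factor.

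All these results require $d$ to grow linearly with $n$. For stable irrationality, Schreieder \cite{Schr} obtained a logarithmic bound. Hotchkiss \cite{Hot} and B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} recently removed the dependence on $n$ for hypersurfaces of degree at least $5$ and $4$, respectively. Their reference varieties are quadric bundles, so that their obstruction is $2$-torsion and does not exclude conic bundles. For conic bundles, the recent bound of Fiammengo \cite{Fia}, which builds on \cite{CS}, is still linear in $n$.

In another direction, Schoen \cite{Scho} showed that very general hypersurfaces of large degree relative to the dimension are not dominated by products. A Fano variety is uniruled, hence always dominated by a product. We show that the degree of such a map is nevertheless strongly constrained.

\begin{Def}
Let $X$ be a variety of dimension $n\ge2$ over an algebraically closed field. A {\it product domination} of $X$ is a dominant rational map $V_1\times V_2\dra X$ with $\dim V_i>0$ and $\dim V_1+\dim V_2=n$. It is a {\it uniruling} if $V_2=\mbP^1$. We write $\pd(X)$ and $\ur(X)$ for the greatest common divisors of the degrees of all product dominations and of all unirulings, respectively. The value is $0$ if there are no such maps.
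\end{Def}

Clearly $\pd(X)$ divides $\ur(X)$.

\begin{Thm}\label{thm:cover}
Let $X$ be an $m$-fold cyclic cover of $\mbP^n$ branched along a very general divisor of degree $d$, where $n\ge3$, $m\ge2$ and $m\mid d$. Let $p$ be a prime.
\begin{enumerate}
\item Assume $d\ge6$, and $d\ge10$ if $m=2$. If $p<d$, then $p$ divides $\ur(X)$.
\item If $4p<d$ and $(m,p)\ne(2,2)$, then $p$ divides $\pd(X)$.
\end{enumerate}
\end{Thm}

The set of primes in (1) is optimal when $m<d$ and $X$ is Fano of index at least $2$ (Remark \ref{rem:sharp}). For hypersurfaces, we obtain all primes $p<d$ for arbitrary products.

\begin{Thm}\label{thm:hyp}
Let $X\subset\mbP^{n+1}$ be a very general hypersurface of degree $d\ge9$, where $n\ge3$. Then every prime $p<d$ divides $\pd(X)$.
\end{Thm}

The projective space plays no special role.

\begin{Thm}\label{thm:gen}
Let $Z$ be any smooth projective variety and $H$ a very ample divisor on $Z$. If $\dim Z=n$, then Theorem \ref{thm:cover} holds for the cover of $Z$ obtained by taking the $m$th root of a very general section of $dH=m\cdot\frac dmH$. If $\dim Z=n+1$, then Theorem \ref{thm:hyp} holds for a very general member of $|dH|$.
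\end{Thm}

We record some consequences for stable birational geometry.

\begin{Cor}\label{cor}
Let $X$ be as in Theorem \ref{thm:cover}(1) or Theorem \ref{thm:hyp}, or their analogues in Theorem \ref{thm:gen}.
\begin{enumerate}
\item $X$ is not retract rational, and it is not stably birational to a variety of dimension less than $n$.
\item $X$ is not stably birational to a conic bundle of dimension $n$.
\item If Theorem \ref{thm:cover}(2) or Theorem \ref{thm:hyp} applies to $X$ for some $p$, then $X$ is not stably birational to an $n$-dimensional product of two positive-dimensional varieties.
\end{enumerate}
\end{Cor}

Thus both conclusions of Okada's theorem hold with a degree bound independent of $n$. The second holds up to stable birational equivalence, and also when the covering degree is a power of $2$. We do not reach the lowest degrees: nothing is proved here about cubic hypersurfaces or quartic double spaces. We also make no claim about decomposition of the diagonal.

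The heart of the proof is in Section \ref{sec:chain}. We find affine hypersurfaces with an action of $\mbZ/p^k$ whose successive fixed loci form a chain of divisors. Smith theory, applied $k$ times, shows that their intersection form modulo $p$ cannot come from a variety of smaller dimension. Equivariant localization of algebraic cycles has been used before to bound dimensions of fixed loci, for instance by Haution \cite{Hau}. Our degenerations rescale a nonlinear normal coordinate, a device which also appears in \cite{BBPZ}.

\section{Preliminaries}\label{sec:prelim}

We collect the formal properties of $\ur$ and $\pd$, and then outline the proof. All fields have characteristic $0$. By spreading out, neither invariant changes under an extension of algebraically closed fields. We write $\kappa(w)$ for the residue field of a valuation $w$.

\begin{Thm}[{Abhyankar \cite{Abh}; see \cite[VI.1.2]{Kol2}}]\label{thm:abh}
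Let $A$ be a regular local ring of dimension at least $2$, essentially of finite type over $\mbC$ or $\mbC[[\ep]]$, with residue field $\kappa$. Let $w$ be a valuation of its fraction field which dominates $A$ and satisfies $\operatorname{trdeg}_\kappa\kappa(w)=\dim A-1$. Then $\kappa(w)$ is ruled over $\kappa$.
\end{Thm}

\begin{Lem}\label{lem:retract}
Let $X$ be a smooth projective $n$-fold and $p$ a prime dividing $\ur(X)$. Suppose that there are rational maps
\[
(f,h)\colon X\dra Y\times\mbA^N,\qquad \rho\colon Y\times\mbA^N\dra X
\]
whose composite is defined and is the identity. Then $\dim Y\ge n$. If equality holds, then there is a dominant map $Y\dra X$ of degree prime to $p$.
\end{Lem}

\begin{proof}
For general $c\in\mbA^N$, set $\Phi(x,s)=\rho(f(x),(1-s)h(x)+sc)$. This map is defined at the generic points of $X\times\{0\}$ and $X\times\{1\}$. Its restrictions are $\varphi_0=\mathrm{id}$ and $\varphi_1=\rho(-,c)\circ f$. Since $\varphi_0$ is dominant, the self-map $(\Phi,s)$ of $X\times\mbA^1$ is dominant. Let $e$ be its degree.

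Fix $i\in\{0,1\}$, and extend the valuation of the divisor $X\times\{i\}$ of the target to the source. Then $e=\sum e_wf_w$, where $w$ runs over the extensions and $e_w,f_w$ are the ramification index and the residue degree. The valuation of the divisor $X\times\{i\}$ of the source occurs exactly when $\varphi_i$ is dominant, and then contributes $\deg\varphi_i$. Every other $w$ has a center of codimension at least $2$. By Theorem \ref{thm:abh}, its $f_w$ is the degree of a uniruling of $X$.

Hence $\deg\varphi_1\equiv e\equiv\deg\varphi_0=1\pmod p$, where a non-dominant map has degree $0$. Both assertions follow, as $\varphi_1$ factors through $Y$.
\end{proof}

For unirulings, the next lemma is a version of the specialization results of Matsusaka and Koll\'ar \cite[IV.1]{Kol2}.

\begin{Lem}\label{lem:spec}
Let $\mcX$ be a flat affine scheme of finite type over $R=\mbC[[\ep]]$. Assume that its special fiber $W$ and its geometric generic fiber $X$ are integral of dimension $n\ge2$. Then $\pd(W)\mid\pd(X)$ and $\ur(W)\mid\ur(X)$.
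\end{Lem}

\begin{proof}
Let $V_1\times V_2\dra X$ be a product domination of degree $e$. After adjoining a root of $\ep$, it is defined over $K=\mbC((\ep))$. The generic point of $W$ defines a discrete valuation with uniformizer $\ep$. After adjoining a further root, Abhyankar's lemma lets us assume that all its extensions $w$ to $K(V_1\times V_2)$ are unramified. Then
\[
e=\sum_w[\kappa(w):\mbC(W)].
\]
It suffices to show that each $\kappa(w)$ is the function field of a product of two positive-dimensional varieties, and that it is ruled if $V_2=\mbP^1$.

Let $w_i$ be the restriction of $w$ to $K(V_i)$. Residual transcendence degree is bounded by transcendence degree in each step of $K\subset K(V_i)\subset K(V_1\times V_2)$. Therefore $\operatorname{trdeg}_\mbC\kappa(w_i)=\dim V_i$. Lifting a transcendence basis, we see that $\mcO_{w_i}$ is a localization of a finite extension of $R[x_1,\dots,x_{\dim V_i}]_{(\ep)}$. It has uniformizer $\ep$, so it is essentially smooth over $R$.

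Thus $A=\mcO_{w_1}\otimes_R\mcO_{w_2}$ is regular, and $A/\ep A=\kappa(w_1)\otimes_\mbC\kappa(w_2)$ is a domain. The ring $\mcO_w$ dominates the localization of $A$ at a prime $\mathfrak q\ni\ep$. If $\mathfrak q\ne(\ep)$, then $\kappa(w)$ is ruled by Theorem \ref{thm:abh}. If $\mathfrak q=(\ep)$, then $\kappa(w)$ is the fraction field of $\kappa(w_1)\otimes\kappa(w_2)$.

Finally, suppose that $V_2=\mbP^1$. Then $w_2$ is either the valuation of the special fiber of $\mbP^1_R$ or is centered at a closed point. In both cases $\kappa(w_2)\cong\mbC(s)$.
\end{proof}

We will degenerate $X$ to a variety $W$ fibered over a curve $B$ of positive genus. The genus forces one factor of a dominating product to be vertical. That factor is then constant over $\mbC(B)$ and has no monodromy. On the other hand, the fibers of $W\to B$ will have local monodromy of order $p^k$. We show that the other factor is too small to account for it.

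\section{Fixed loci of chain polynomials}\label{sec:chain}

\subsection{The hypersurfaces $U_k$}

In this section and the next, we fix a prime $p$, a polynomial $F$ in $r$ variables and a connected smooth projective variety $S$ over $\mbC$, subject to one of the following conditions.
\begin{itemize}
\item[(I)] $r=1$ and $F=z^m$, where $m\ge2$ and $(m,p)\ne(2,2)$. The variety $S$ is arbitrary.
\item[(II)] $r=2$ and $F=z^m-w^l$, where $m,l\ge2$ are not both $2$, and $S=\mbP^1$.
\end{itemize}
For $k\ge1$ we set
\[
c_k(t;y)=y_1^py_2+y_2^py_3+\cdots+y_{k-1}^py_k+t\,y_k^p,
\]
and we set $c_0=0$. Define
\[
U_k=(F=1+c_k(1;y))\subset\mbA^{r+k},\qquad \nu=\dim U_k=k+r-1.
\]

The polynomial $F-c_k(1;y)$ is weighted homogeneous with positive weights. Its only critical point is the origin. Indeed, suppose that $y\neq0$ at a critical point, and let $j$ be the least index with $y_j\ne0$. The derivative in $y_j$ forces $j<k$ and $y_{j+1}=0$. The derivative in $y_{j+1}$ is then nonzero.

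By \cite[Theorem 6.5, Lemma 9.4]{Mil}, $U_k$ is smooth and has the homotopy type of a wedge of $\nu$-spheres. We put
\[
H_k=\widetilde H_\nu(U_k,\mbZ)\subset H^\nu_c(U_k,\mbZ),
\]
using Poincar\'e duality. The inclusion is an equality if $\nu>0$. Let $\langle a,b\rangle=\int_{U_k}a\cup b$ be the intersection form.

The form on $H_0$ is nonzero modulo $p$. In case (I), this is because $H_0$ is the root lattice $A_{m-1}$. In case (II), it is because $U_0$ is a curve of positive genus.

The group $\mu=\mu_{p^k}$ acts on $U_k$ by
\begin{equation}\label{eq:action}
y_j\mapsto\zeta^{\lambda_j}y_j,\qquad \lambda_j=(-1)^{k-j}p^{j-1},
\end{equation}
fixing the variables of $F$. We let it act trivially on $S$. For $k\ge1$, the fixed locus of the subgroup $\mu_p$ is the divisor $(y_1=0)$. Together with its action of $\mu/\mu_p\cong\mu_{p^{k-1}}$, this divisor is $U_{k-1}$.

\subsection{Negligible forms}

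Varieties with a $\mu$-action are allowed to be empty or disconnected. Let $M$ be a smooth quasi-projective one. We call a class in $H^*(M,\mbZ)$ {\it admissible} if it is the class of a $\mu$-invariant algebraic cycle.

Let $v$ be the first Chern class of a faithful character of $\mu$. The equivariant Chow ring $\CH^*_\mu(M)$ of \cite{EG} is generated as a $\mbZ[v]$-module by the classes of invariant cycles. This is \cite[Theorem 2.1]{Bri}, applied to the $\mathbb G_m$-variety $(M\times\mathbb G_m)/\mu$. We will use two consequences.
\begin{itemize}
\item[(A)] The admissible classes form the image of $\CH^*_\mu(M)\to H^*(M,\mbZ)$. Hence they are stable under products and equivariant pullbacks.
\item[(B)] If $G=\mu_p$ acts trivially on $M$, then every element in the image of $\CH^*_\mu(M)\to H^*_G(M,\mbZ)$ is a polynomial in $v$ with admissible coefficients.
\end{itemize}

Let $V$ be a smooth projective $\mu$-variety. For $A\in H^*(U_k\times V\times S,\mbZ)$ and a compactly supported class $a$ on $U_k$, we write
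\[
A(a)=\mathrm{pr}_{V\times S\,*}(A\cup a)\in H^*(V\times S,\mbZ).
\]

\begin{Def}
A bilinear form on $H_k$ is {\it negligible} if it is a finite sum of forms
\begin{equation}\label{eq:negl}
(a,b)\mapsto\int_{V\times S}A(a)\cup A'(b),
\end{equation}
where $A,A'$ are admissible and all components of $V$ have dimension less than $\dim U_k$.
\end{Def}

Note that the dimension of $S$ is not counted.

\begin{Lem}\label{lem:support}
Let $C$ be an invariant $\nu$-cycle on $U_k\times U_k$, none of whose components dominates both factors. Then $(a,b)\mapsto\int_Ca\times b$ is negligible.
\end{Lem}

\begin{proof}
By linearity and symmetry, we may assume that $C$ is one orbit of components and does not dominate the first factor. Let $V^\circ$ be an equivariant resolution of the closure of its first projection. Let $V$ be an equivariant smooth projective compactification of $V^\circ$.

The graph of the proper map $V^\circ\to U_k$ is closed in $U_k\times V$. Let $A$ be its class. Then $A(a)$ is the pullback of $a$ to $V^\circ$, extended by zero. Let $A'$ be the class of the closure in $V\times U_k$ of the birational transform of $C$. By the projection formula, $\int_Ca\times b=\int_VA(a)\cup A'(b)$. Replacing $A$ and $A'$ by $A\times[\mathrm{pt}]$ and $A'\times[S]$ gives the form \eqref{eq:negl}.
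\end{proof}

\subsection{Descent along the chain}

\begin{Prop}\label{prop:smith}
Let $e$ be an integer. If $e\langle\ ,\ \rangle$ is congruent modulo $p$ to a negligible form on $H_k$, then $p\mid e$.
\end{Prop}

\begin{proof}
We use induction on $k$. For $k=0$ all negligible forms vanish. In case (I), $V$ is empty. In case (II), $V$ is finite, and $A(a)$ is a class of odd degree on $V\times\mbP^1$. Since $\langle\ ,\ \rangle$ is nonzero modulo $p$, we get $p\mid e$.

Now let $k\ge1$. Put $U=U_k$ and $G=\mu_p$, and let $i\colon U'=U^G=U_{k-1}\to U$ be the inclusion. Recall that $H^*(G,\mbZ)=\mbZ[v]/(pv)$.

We split each $V$ into $\mu$-orbits of components. We may assume that in each term \eqref{eq:negl} the classes $A,A'$ are homogeneous, with codimensions adding up to $\nu+\dim(V\times S)$. All other degrees contribute zero. Write
\begin{equation}\label{eq:three}
e\langle\ ,\ \rangle=\theta_0+\theta_1+p\,\theta_2 .
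\end{equation}
Here $\theta_0$ collects the terms in which $G$ acts trivially on $V$, and $\theta_1$ collects the others. All the forms in \eqref{eq:three} are integral and $G$-invariant.

\smallskip
{\it Step 1: passing to $H_{k-1}$.}
Let $a\in H_{k-1}$, regarded as an equivariant class on $U'$. Consider its equivariant Gysin image
\[
i_*a\in H^{\nu+1}_{c,G}(U,\mbZ)=H^{\nu+1}(G,R\Gamma_c(U,\mbZ)).
\]
Its image in $H^{\nu+1}_c(U,\mbZ)=H_{\nu-1}(U,\mbZ)$ lies in $\widetilde H_{\nu-1}(U,\mbZ)=0$. Since $\tau_{\le\nu}R\Gamma_c(U,\mbZ)=H_k[-\nu]$, the class $i_*a$ comes from a unique class $\hat a\in H^1(G,H_k)$.

For a $G$-invariant integral form $\theta$ on $H_k$, we define an $\mbF_p$-valued form $\Phi\theta$ on $H_{k-1}$ by
\[
\Phi\theta(a,b)\,v=\pm\theta_*(\hat a\cup\hat b)\in H^2(G,\mbZ)=\mbF_p\,v,
\]
with a sign depending only on $\nu$, fixed in Step 2. The operation $\Phi$ is additive, so $\Phi(p\theta_2)=0$.

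We also have $\Phi\theta_0=0$. Indeed, each term of $\theta_0$ factors through $G$-equivariant maps from $H_k$ to $\Lambda=H^*(V\times S,\mbZ)/\text{torsion}$. The action on $\Lambda$ is trivial, so $H^1(G,\Lambda)=\operatorname{Hom}(G,\Lambda)=0$.

\smallskip
{\it Step 2: computing $\Phi$ by equivariant integration.}
Lift the classes $A,A'$ to the equivariant Chow ring. The integrals defining $\langle\ ,\ \rangle$ and $\theta_1$ then make sense in $G$-equivariant cohomology. Each is induced by a morphism
\[
R\Gamma_c(U,\mbZ)\otimes^L R\Gamma_c(U,\mbZ)\to\mbZ[-2\nu]
\]
in the derived category of $G$-modules. Its restriction to $H_k[-\nu]\otimes H_k[-\nu]$ is a morphism between modules placed in the same degree, so it is determined by the underlying bilinear form. Hence, with the appropriate choice of sign, $\Phi\theta(a,b)v$ is the equivariant integral evaluated on $i_*a$ and $i_*b$, for both of these forms $\theta$.

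The normal bundle of $U'$ is trivialized by $y_1$, and $G$ acts on it by a faithful character. We take $v$ to be its Euler class. The self-intersection formula then gives
\[
\Phi\langle\ ,\ \rangle=\langle\ ,\ \rangle\bmod p\quad\text{on }H_{k-1}.
\]

\smallskip
{\it Step 3: localization.}
Consider one term of $\theta_1$. Let $V'=V^G$, and let $\mathcal N$ be its normal bundle in $V$. Then $V'$ is a smooth projective $\mu/G$-variety. No component of $V$ is fixed pointwise by $G$, so all components of $V'$ have dimension less than $\nu-1=\dim U'$.

Restriction to the fixed locus is an isomorphism on $H^*_G(-,\mbZ)[v^{-1}]$ by the localization theorem \cite[Section 3.1]{AP}. Thus, in $\mbF_p[v^{\pm1}]$,
\begin{equation}\label{eq:loc}
\int_{V\times S}A(i_*a)\cup A'(i_*b)
=\int_{V'\times S}\frac{\bar A(a)\cup \bar A'(b)}{c_{\mathrm{top}}^G(\mathcal N)}.
\end{equation}
Here $\bar A,\bar A'$ are the equivariant restrictions of $A,A'$ to $U'\times V'\times S$, and we have used the projection formula for $i$.

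By (B), the classes $\bar A$, $\bar A'$ and $c^G_{\mathrm{top}}(\mathcal N)$ are polynomials in $v$ with admissible coefficients. On each orbit of components of $V'$, the last one has leading coefficient prime to $p$, and its other coefficients are nilpotent. So its inverse is a Laurent polynomial in $v$ with admissible coefficients.

Expand the right side of \eqref{eq:loc} and take the coefficient of $v$. By (A), the result is the reduction of a negligible form on $H_{k-1}$.

\smallskip
Applying $\Phi$ to \eqref{eq:three}, we conclude that $e\langle\ ,\ \rangle$ is congruent modulo $p$ to a negligible form on $H_{k-1}$. By induction, $p\mid e$.
\end{proof}

\section{Twisted fibrations over curves}\label{sec:twist}

Let $B$ be a smooth affine curve and $t$ a regular function on $B$ having a simple zero. For $k\ge1$ we set
\begin{equation}\label{eq:W}
W=(F=1+c_k(t;y))\subset B\times\mbA^{r+k}.
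\end{equation}
Let $K=\mbC(B)$, and let $Y$ be the generic fiber of $W\to B$.

The extension $L=K(\tau)$ with $\tau^{p^k}=t$ is Galois with group $\mu$. The coordinates $\tau^{\lambda_j}y_j$ identify $Y_L$ with $U_k\times_\mbC L$. Under this identification, the Galois action is the diagonal one given by \eqref{eq:action}. In particular, $Y$ is smooth and geometrically integral. As $W$ has no vertical component, it is integral.

The goal of this section is the following.

\begin{Prop}\label{prop:W}
In case {\rm(I)}, if $B$ has genus at least $2$, then $p\mid\pd(W)$. In case {\rm(II)}, if $B$ has genus at least $1$, then $p\mid\ur(W)$.
\end{Prop}

We first treat the generic fiber.

\begin{Lem}\label{lem:fiber}
Let $D$ be a smooth projective integral $K$-scheme with $\dim D<\nu$. Then any generically finite dominant $K$-rational map $T=D\times_\mbC S\dra Y$ has degree $e$ divisible by $p$.
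\end{Lem}

\begin{proof}
Write $U=U_k$, and let $\Gamma\subset T\times_KY$ be the closure of the graph. There is a proper closed subset $Y'\subset Y$ such that, over $Y\setminus Y'$, the map $\Gamma\to Y$ is finite \'etale of degree $e$ and $\Gamma\to T$ is an open immersion. By the localization sequence for Chow groups,
\begin{equation}\label{eq:comp}
\Gamma\circ\Gamma^t=e\Delta_Y+C\quad\text{in }\CH_\nu(Y\times_KY),
\end{equation}
where the cycle $C$ is supported on $(Y'\times Y)\cup(Y\times Y')$.

Shrink $B$ so that the given simple zero is the only zero of $t$. Let $\tilde B\to B$ be the cover $\tau^{p^k}=t$. This is a smooth connected curve, and the point $o=(\tau=0)$ is fixed by $\mu$.

Take a projective model of $D$ over $B$, pull it back to $\tilde B$, and resolve equivariantly. We obtain a smooth $\mu$-variety $\mcD$, flat and projective over $\tilde B$, with generic fiber $D_L$. We may assume that its fiber $\mcD_o=\sum m_jD_j$ has smooth components. The closure of $\Gamma_L$ in $\mcD\times S\times U$ is invariant, so its class $\gamma$ is admissible.

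For $a,b\in H_k$ we have classes $\gamma(a),\gamma(b)\in H^\nu(\mcD\times S,\mbZ)$. The fibers of $\mcD\to\tilde B$ are homologous, so the number
\[
I(a,b)=\int_{[\mcD_s]\times S}\gamma(a)\cup\gamma(b)
\]
does not depend on $s\in\tilde B$. We compute it in two ways.

For $s=o$, it is $\sum_j m_j\int_{D_j\times S}\gamma(a)\cup\gamma(b)$. This is a negligible form. Indeed, we take $V=\coprod D_j$, which has dimension $\dim D<\nu$, and note that $m_j$ is constant on orbits.

For general $s$, spreading out \eqref{eq:comp} gives
\[
I(a,b)=e\langle a,b\rangle+\int_{\bar C_s}a\times b,
\]
where $\bar C$ is the closure of $C_L$ in $U\times U\times\tilde B$. The Borel--Moore class of $\bar C_s$ is independent of $s$, so we may replace $\bar C_s$ by $\bar C_o$. The cycle $\bar C_o$ is invariant. It is supported on $(P\times U)\cup(U\times P)$, where $P$ is the fiber at $o$ of the closure of $Y'_L$ in $U\times\tilde B$. Since $\dim P<\nu$, the form defined by $\bar C_o$ is negligible by Lemma \ref{lem:support}.

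Therefore $e\langle\ ,\ \rangle$ is negligible, and $p\mid e$ by Proposition \ref{prop:smith}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:W}]
Let $V_1\times V_2\dra W$ be a product domination with $V_1,V_2$ smooth and projective. In case (II) we assume $V_2=\mbP^1$.

Embed the smooth completion $\bar B$ of $B$ in its Jacobian. The composite map from $V_1\times V_2$ to the Jacobian is a morphism of the form $\alpha_1+\alpha_2$, where $\alpha_i$ is defined on $V_i$. Its image is $\bar B$.

In case (II), $\alpha_2$ is constant. In case (I), if both $\alpha_i$ were nonconstant, then $\bar B$ would be stable under infinitely many translations. This is impossible in genus at least $2$. After exchanging the factors if necessary, we may again assume that $\alpha_2$ is constant.

Let $D$ be the generic fiber of $V_1\to\bar B$, and set $S=V_2$. We obtain a $K$-rational map $D\times_\mbC S\dra Y$ of the same degree, and $\dim D=\nu-\dim S<\nu$. Now apply Lemma \ref{lem:fiber}.
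\end{proof}

\section{Proof of Main Theorems}\label{sec:proof}

\begin{proof}[Proof of Theorems \ref{thm:cover}, \ref{thm:hyp} and \ref{thm:gen}]
It is enough to prove Theorem \ref{thm:gen}. Let $q=\dim Z$. Choose sections $s_0,\dots,s_q$ of $H$ such that the functions $u_i=s_i/s_0$, $1\le i\le q$, are local coordinates at a point of $Z$. Let $Z^\circ$ be an affine neighborhood of that point on which $u=(u_1,\dots,u_q)$ is \'etale and has no other zero.

These data, together with a basis of $H^0(Z,dH)$, are defined over a countable algebraically closed field $k_0\subset\mbC$. Let $\sigma\in H^0(Z,dH)$ have coordinates algebraically independent over $k_0$. Let $X$ be the cover or the divisor defined by $\sigma$.

For $\delta\in\{3,4\}$, set $g=\xi_1^\delta+\xi_2^\delta-1$ and $B=(g=0)\subset\mbA^2$. The curve $B$ has genus $1$ or $3$, respectively, and $t=\xi_1$ has a simple zero at $(0,1)$. Over $R=\mbC[[\ep]]$ we define
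\[
\mcZ=(u_i=\ep\xi_i\ \ (1\le i\le q),\ \ g=\ep w)\subset Z^\circ\times\mbA^q_\xi\times\mbA^1_w\times\operatorname{Spec}R .
\]
This scheme is smooth over $R$, and its generic fiber is $Z^\circ_{\mbC((\ep))}$. Its special fiber is $B\times\mbA^{q-1}$, with coordinates $w,\xi_3,\dots,\xi_q$ on the second factor.

In the case of a cover we adjoin one more coordinate $z$. We then choose $\delta$, $F$ and the chain variables as follows. In the first row, $l=2$ if $m\ge3$ and $l=3$ if $m=2$.
\[
\begin{array}{l|c|c|c|c}
\text{Case}&\delta&F&(y_1,\dots,y_k)&\text{degree}\\ \hline
\text{Theorem \ref{thm:cover}(1)}&3&z^m-w^l&(\xi_3,\dots,\xi_q)&\max(3l,p+1)\\
\text{Theorem \ref{thm:cover}(2)}&4&z^m&(\xi_3,\dots,\xi_q,w)&4p+1\\
\text{Theorem \ref{thm:hyp}, $p$ odd}&4&w^2&(\xi_3,\dots,\xi_q)&\max(8,p+1)\\
\text{Theorem \ref{thm:hyp}, $p=2$}&4&\xi_3^3&(\xi_4,\dots,\xi_q,w)&9
\end{array}
\]
The first row is an instance of (II), and the others are instances of (I). The last column gives the degree in $\xi$ of
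\[
\Psi=F-1-c_k(\xi_1;y)
\]
after the substitution $w=g/\ep$. By our hypotheses, it is at most $d$ in every case.

Let $\mcX$ be the hypersurface $\Psi=\ep\sigma/s_0^d$. It lies in $\mcZ\times\mbA^1_z$ in the first two rows and in $\mcZ$ in the last two. It is flat over $R$, and its special fiber is the variety $W$ of \eqref{eq:W}.

A polynomial of degree at most $d$ in $\xi=u/\ep$ becomes a section of $dH$ when multiplied by $s_0^d$. Hence the generic fiber of $\mcX$ is a dense open subset of the cover, or the divisor, defined by $\ep\sigma+\sigma'$, where $\sigma'$ is a section of $dH$ defined over $k_0(\ep)$. The coordinates of $\ep\sigma+\sigma'$ are algebraically independent over $k_0$.

So $X$ and the geometric generic fiber of $\mcX$ are both birational to base changes of the geometric generic member of the family over $k_0$. They are therefore integral and have the same $\ur$ and $\pd$. By Lemma \ref{lem:spec}, we have $\ur(W)\mid\ur(X)$ and $\pd(W)\mid\pd(X)$. Proposition \ref{prop:W} completes the proof.
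\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The hypothesis of Lemma \ref{lem:retract} holds whenever $X$ is stably birational to $Y$. It holds with $Y$ a point if $X$ is retract rational. Since $3\mid\ur(X)$, we obtain (1).

If $Y$ is an $n$-fold stably birational to $X$, the same lemma gives a dominant map $Y\dra X$ of degree prime to $3$. A conic bundle has a uniruling of degree at most $2$. If $Y$ were a conic bundle, the composite would be a uniruling of $X$ of degree prime to $3$. This proves (2).

In (3), we have a prime $p$ dividing $\pd(X)$, and hence $\ur(X)$. If $Y$ were a product, Lemma \ref{lem:retract} would give a product domination of $X$ of degree prime to $p$, which is a contradiction.
\end{proof}

\begin{Rem}\label{rem:sharp}
Let $X=(z^m=f)$ be as in Theorem \ref{thm:cover} and set $a=d/m$. Assume that the Fano index $n+1+a-d$ is at least $2$.

Let $x\in\mbP^n$ be a general point. The line $x+s\eta$ lifts to $X$ exactly when the coefficients of $s^{a+1},\dots,s^d$ in the power series $(f(x+s\eta)/f(x))^{1/m}$ vanish. These are equations of degrees $a+1,\dots,d$ in $\eta\in\mbP^{n-1}$. Lifted lines through a general point of $X$ are free, so the equations define a smooth complete intersection of degree $d!/a!$.

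Cutting the family of lifted lines by general Pl\"ucker hyperplanes, we obtain unirulings whose degrees add up to $d!/a!$. Thus $\ur(X)$ divides $d!/a!$. If $m<d$, then $d$ is composite. So, under the assumptions on $d$ in Theorem \ref{thm:cover}(1), the primes dividing $\ur(X)$ are exactly the primes less than $d$.
\end{Rem}

\end{document}
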